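\documentclass{amsproc}
\usepackage{amssymb}

\numberwithin{equation}{subsection}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}
\newcommand*{\D}{\,\mathrm{d}}
\newcommand*{\cbb}{\mathbb C}
\newcommand*{\hh}{\mathcal H}
\newcommand*{\kk}{\mathcal K}
\newcommand*{\sss}{\mathcal S}
\newcommand*{\alg}{\mathcal A}
\newcommand*{\rr}{\mathcal R}
\newcommand*{\mm}{\mathcal M}
\newcommand*{\afr}{\mathfrak A}
\newcommand*{\bfr}{\mathfrak B}
\newcommand*{\ogr}[1]{\boldsymbol B(#1)}
\newcommand*{\is}[2]{\langle#1,#2\rangle}

\begin{document}
\title[Reflexivity of jointly subnormal families]
{Reflexivity of jointly subnormal families of operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

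\begin{abstract}
Every jointly subnormal family of bounded Hilbert space operators, and in particular every subnormal tuple, is shown to be reflexive. The weak$^*$ closed unital algebra generated by such a family is proved to be closed in the weak operator topology and to have the factorization property $(\mathbb A_1(1))$. The theorem of Olin and Thomson is thereby extended from one operator to any number of operators, with no assumption on the joint spectrum. The proof is based on an approximation procedure in which an unbounded density is truncated and the resulting error is absorbed by a small change of a vector.
\end{abstract}
\maketitle

\section{Introduction}
The study of reflexive operator algebras began with Sarason's paper \cite{sar}, where normal operators and analytic Toeplitz operators were shown to be reflexive. The case of an isometry was settled by Deddens \cite{ded}. Soon after Brown \cite{bro} found invariant subspaces for subnormal operators, Olin and Thomson \cite{o-t} proved that every subnormal operator is reflexive. They also showed that the weak$^*$ continuous functionals on the algebra it generates come from operators of rank one. The optimal constant in this factorization is due to Bercovici and Conway \cite{b-c} (see \cite{con} for an account of the one-variable theory).

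It is a long-standing question whether the theorem of Olin and Thomson holds for subnormal tuples (cf.\ \cite{mcc,esch1,did}). Such tuples have nontrivial joint invariant subspaces by a result of Yan \cite{yan}, but their reflexivity has been established only under additional assumptions. One group of results treats tuples satisfying algebraic relations: commuting isometries \cite{ber}, jointly quasinormal families \cite{a-p}, spherical isometries \cite{did} and more general multivariable isometries \cite{esch2}. Another treats tuples whose spectrum is rich in the ball \cite{esch1}, or in a strictly pseudoconvex or bounded symmetric domain \cite{d-e} (see also \cite{mcc}). The obstacle in general is that these arguments, like the one-variable ones, depend on the function theory of a particular domain. No such theory is at hand for an arbitrary compactly supported measure on $\cbb^d$. As far as we know, the question has remained open even for pairs.

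In this paper we answer it in the affirmative. Theorem \ref{main} states that every jointly subnormal family, of any cardinality, is reflexive and generates an algebra with property $(\mathbb A_1(1))$. Each weak$^*$ closed subspace of this algebra is reflexive as well (cf.\ Corollary \ref{subspaces}). None of the reflexivity theorems quoted above is used in the proof.

The method resembles the approximation scheme by which Budzy\'nski, Jab{\l}o\'nski, Jung and Stochel \cite{bjjs} proved the subnormality of unbounded weighted shifts on directed trees. They cut off a consistent system of measures at a finite level and readjust the weights so that the consistency identity stays exactly true. They then apply the bounded theory and pass to a weak-type limit. Here the unbounded object is an annihilating density that just fails to be square integrable. We cut it off at a finite level and readjust a vector so that the annihilation identity stays exactly true (Lemma \ref{trunc}). Invariant subspaces can then be used, and a weak-type limit recovers the original density (Theorem \ref{limit}). In contrast to \cite{bjjs}, there is no formula for the readjustment; it is supplied by Ekeland's variational principle. Applying this to the resolvent of an operator that preserves all invariant subspaces, we find that the operator is a multiplication (Propositions \ref{pointwise} and \ref{mult}).

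Several ideas are borrowed. A variational principle was used to produce invariant subspaces, in a different way, by Atzmon and Godefroy \cite{a-g}. The extremal problem in $L^p$, $p>2$, in the proof of Proposition \ref{factor} is Thomson's device \cite{tho} (see also \cite{bre,tre}); we add a random choice of the underlying measure, which makes it apply to all weak$^*$ continuous functionals. The passage from factorization to the reflexivity of subspaces is standard (cf.\ \cite{l-s,h-n}).

\section{Preliminaries}
\subsection{Notation and terminology}
All Hilbert spaces are complex, and $\ogr\hh$ denotes the algebra of bounded operators on $\hh$. The symbol $\D A$ refers to area measure on $\cbb$.

For $\sss\subseteq\ogr\hh$, let $\alg(\sss)$ be the unital algebra generated by $\sss$ (no closure is taken). Let $\rr(\sss)=\operatorname{Alg}\operatorname{Lat}\sss$ be the set of all $C\in\ogr\hh$ that preserve every closed subspace invariant for $\sss$. This is a unital algebra, closed in the weak operator topology, and
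\begin{align}\label{local}
C\in\rr(\sss)\iff Cf\in\overline{\alg(\sss)f}\ \text{ for every } f\in\hh.
\end{align}
The family $\sss$ is {\em reflexive} if $\rr(\sss)$ is the closure of $\alg(\sss)$ in the weak operator topology. It is {\em jointly subnormal} if there are a Hilbert space $\kk\supseteq\hh$ and commuting normal operators $N_S\in\ogr\kk$, $S\in\sss$, such that $N_Sf=Sf$ for all $f\in\hh$ and $S\in\sss$. A finite jointly subnormal family is a {\em subnormal tuple}.

The predual of a weak$^*$ closed subspace $\mathcal W$ of $\ogr\hh$ is a quotient of the trace class. Hence every weak$^*$ continuous linear functional $L$ on $\mathcal W$ with $\|L\|<1$ has the form
\begin{align}\label{nuclear}
L(T)=\sum_{j=1}^\infty\is{Tf_j}{k_j},\quad T\in\mathcal W,\qquad\text{where }\ \sum_{j=1}^\infty\|f_j\|\,\|k_j\|<1.
\end{align}
If a single term suffices for every such $L$, then $\mathcal W$ is said to have {\em property} $(\mathbb A_1(1))$.

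\subsection{A function model}
By a {\em model} we mean a triple $(\mu,\afr,\hh)$, where $\mu$ is a finite positive measure on a measurable space $X$, $\afr$ is a unital subalgebra of $L^\infty(\mu)$, and $\hh$ is a closed subspace of $L^2(\mu;\ell^2)$ with $\afr\hh\subseteq\hh$. We identify members of $\afr$ with the corresponding multiplication operators on $\hh$, so that $\rr(\afr)\subseteq\ogr\hh$ is defined.

For $f\in\hh$, write $|f|$ for the function $x\mapsto\|f(x)\|_{\ell^2}$, define $\D\mu_f=|f|^2\D\mu$, and let $[f]$ be the closure of $\afr f$. If $\nu\ll\mu$ is a finite positive measure, then $P^p(\nu)$ is the closure of $\afr$ in $L^p(\nu)$. Clearly
\begin{align}\label{unitary}
\psi\mapsto\psi f\ \text{ is a unitary map of } P^2(\mu_f)\text{ onto }[f].
\end{align}
The next lemma will reduce the general case to that of a model.

\begin{lem}\label{model}
Let $\sss\subseteq\ogr\hh$ be jointly subnormal and let $f_1,f_2,\ldots\in\hh$. Then there is a closed subspace $\hh_0$ of $\hh$ which contains all $f_j$ and is invariant for $\sss$, such that $\alg(\sss)|_{\hh_0}$ is unitarily equivalent to the algebra of multiplications in some model.
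\end{lem}
\begin{proof}
By Fuglede's theorem, the operators $N_S$ generate a commutative unital $C^*$-algebra, which we identify with $C(X)$ for a compact space $X$. Let $\afr\subseteq C(X)$ be the unital algebra generated by them. Let $\kk_0$ be the smallest closed $C(X)$-invariant subspace of $\kk$ containing all $f_j$. It is an orthogonal sum of countably many cyclic subspaces, so we may write $\kk_0=\bigoplus_nL^2(\mu_n)$, with $C(X)$ acting by multiplication. Choose a finite positive measure $\mu$ such that $\mu_n\ll\mu$ for all $n$. The map $(g_n)_n\mapsto(g_n\sqrt{\mathrm d\mu_n/\mathrm d\mu}\,)_n$ is an isometry of $\kk_0$ into $L^2(\mu;\ell^2)$ that intertwines the multiplications. It remains to take $\hh_0=\hh\cap\kk_0$.
\end{proof}

\subsection{A variational principle}
We need the following result of Ekeland.

\begin{thm}[\mbox{\cite[Theorem 1.1]{eke}}]\label{ekeland}
Let $(Y,\rho)$ be a complete metric space and let $J\colon Y\to\mathbb R$ be continuous and bounded below. Suppose that $\varepsilon,r>0$, $y_0\in Y$ and $J(y_0)\leqslant\inf J+\varepsilon$. Then there is $y\in Y$ such that $\rho(y,y_0)\leqslant r$ and
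\begin{align*}
J(y)-J(y')\leqslant\frac\varepsilon r\,\rho(y,y'),\quad y'\in Y.
\end{align*}
\end{thm}

It will be applied to the metric induced by the Mazur map $h\mapsto h|h|$. Note first that
\begin{align}\label{mazur}
\tfrac12|z-w|(|z|+|w|)\leqslant\big|z|z|-w|w|\big|\leqslant|z-w|(|z|+|w|),\quad z,w\in\cbb.
\end{align}
Indeed, for fixed $|z|$ and $|w|$, the squares of the three expressions are affine functions of the cosine of the angle between $z$ and $w$. So it is enough to consider real $z,w$. If $zw\geqslant0$, the last two expressions are equal. If $zw<0$, then \eqref{mazur} reads $\frac12(|z|+|w|)^2\leqslant|z|^2+|w|^2\leqslant(|z|+|w|)^2$.

Given a finite positive measure $\nu$, put
\begin{align}\label{rho}
\rho(h,h')=\big\|h|h|-h'|h'|\big\|_{L^2(\nu)},\quad h,h'\in L^4(\nu).
\end{align}
By \eqref{mazur} and H\"older's inequality,
\begin{align}\label{compare}
\tfrac12\|h-h'\|_4^2\leqslant\rho(h,h')\leqslant\|h-h'\|_4\,(\|h\|_4+\|h'\|_4).
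\end{align}
Thus $\rho$ is a complete metric on $L^4(\nu)$ which induces the norm topology. Taking $w=1$ in \eqref{mazur}, we also get
\begin{align}\label{near1}
\|h-1\|_2\leqslant2\rho(h,1),\quad h\in L^4(\nu).
\end{align}

\section{A General Setting for Approximation}
Throughout this section $(\mu,\afr,\hh)$ is a model. For a measurable function $G$ and $R>0$, the {\em truncation} $G_R$ is the function equal to $G$ where $|G|\leqslant R$ and to $0$ elsewhere.

\subsection{Truncation of densities}
Replacing $G$ by $G_R$ changes the functional $a\mapsto\int aG\D\nu$. The following lemma shows how to restore it. What matters is that the bound on $d$ does not involve $R$.

\begin{lem}\label{trunc}
Let $\nu\ll\mu$ be a finite positive measure, let $G\in L^{4/3}(\nu)$, and let $R,\theta>0$ be such that
\begin{align}\label{tail}
\|G-G_R\|_{4/3}\leqslant\theta R^{-1/2}.
\end{align}
Then there are $h\in P^4(\nu)$ and $d\in L^2(\nu)$ such that $\|h-1\|_2\leqslant1/R$, $\|d\|_2\leqslant8(1+\theta)$ and
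\begin{align}\label{exact}
\int aG\D\nu=\int ah\,(G_R+d)\D\nu,\quad a\in\afr.
\end{align}
\end{lem}
\begin{proof}
Let $\rho$ be given by \eqref{rho}. The set $Y=\{h\in P^4(\nu)\colon\rho(h,1)\leqslant1/R\}$ is complete with respect to $\rho$, and the function
\begin{align*}
J(h)=\re\int\Big(\tfrac12G_R\,(h-1)^2-(G-G_R)(h-1)\Big)\D\nu
\end{align*}
is continuous on it. If $h\in Y$, then $\|h-1\|_2\leqslant2/R$ by \eqref{near1}, and $\|h-1\|_4\leqslant(2/R)^{1/2}$ by \eqref{compare}. Together with \eqref{tail}, this yields
\begin{align*}
|J(h)|\leqslant\frac R2\cdot\frac4{R^2}+\theta R^{-1/2}\Big(\frac2R\Big)^{1/2}\leqslant\frac{2(1+\theta)}R,\quad h\in Y.
\end{align*}
Since $J(1)=0$, Theorem \ref{ekeland} applies with $y_0=1$, $\varepsilon=2(1+\theta)/R$ and $r=1/(2R)$. We obtain $h\in Y$ such that $\rho(h,1)\leqslant1/(2R)$ and
\begin{align}\label{slope}
J(h)-J(h')\leqslant4(1+\theta)\,\rho(h,h'),\quad h'\in Y.
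\end{align}
In particular, $\|h-1\|_2\leqslant1/R$.

Fix $a\in\afr$. As $\rho(h,1)<1/R$, the function $h+sa$ belongs to $Y$ for small $s>0$. A direct computation gives
\begin{align*}
J(h)-J(h+sa)=s\re\int a\,(G-hG_R)\D\nu+O(s^2),
\end{align*}
while the second inequality in \eqref{mazur} gives
\begin{align*}
\rho(h,h+sa)\leqslant2s\|ah\|_2+s^2\|a^2\|_2.
\end{align*}
Substitute these into \eqref{slope}, divide by $s$ and let $s\to0$. Since $a$ may be multiplied by any unimodular constant, we arrive at
\begin{align*}
\Big|\int a\,(G-hG_R)\D\nu\Big|\leqslant8(1+\theta)\|ah\|_2,\quad a\in\afr.
\end{align*}
Hence $ah\mapsto\int a(G-hG_R)\D\nu$ is a well-defined functional of norm at most $8(1+\theta)$ on the subspace $\afr h$ of $L^2(\nu)$. By the Riesz theorem, it is given by integration against some $d\in L^2(\nu)$ with $\|d\|_2\leqslant8(1+\theta)$. This is \eqref{exact}.
\end{proof}

\subsection{Passing to the limit}
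Suppose that $C\in\rr(\afr)$ and $Cu=\phi u$. By \eqref{local} and \eqref{unitary}, every $G\in L^2(\mu_u)$ that annihilates $\afr$ also annihilates $\phi$. We now extend this to densities of weak type $L^2$.

\begin{thm}\label{limit}
Let $C\in\rr(\afr)$, $u\in\hh$ and $Cu=\phi u$ with $\phi\in P^2(\mu_u)$. Let $G$ be a measurable function such that
\begin{enumerate}
\item[(i)] $\liminf_{n\to\infty}n^{2/3}\int_{\{|G|>n\}}|G|^{4/3}\D\mu_u<\infty$,
\item[(ii)] $\int aG\D\mu_u=0$ for all $a\in\afr$,
\item[(iii)] $\phi G\in L^1(\mu_u)$.
\end{enumerate}
Then $\int\phi G\D\mu_u=0$.
\end{thm}
\begin{proof}
Put $\nu=\mu_u$. By (i), $G\in L^{4/3}(\nu)$, and there is $\theta>0$ such that \eqref{tail} holds for all $R$ in an infinite set of positive integers. All limits below are taken as $R\to\infty$ along this set. Let $h_R$ and $d_R$ be given by Lemma \ref{trunc}, and set $k_R=G_R+d_R\in L^2(\nu)$. The functions $G_R/R$ are bounded by $1$ and tend to $0$ pointwise, so $\|G_R\|_2/R\to0$. Consequently,
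\begin{align}\label{small}
\|h_R-1\|_2\,\|k_R\|_2\leqslant\frac{\|G_R\|_2+8(1+\theta)}R\longrightarrow0.
\end{align}
We compute the limit of $\int\phi k_R\D\nu$ in two ways.

{\sc Step 1.} $\int\phi k_R\D\nu\to\int\phi G\D\nu$.

By \eqref{exact} and \eqref{small}, for every $a\in\afr$ we have
\begin{align*}
\int ad_R\D\nu=\int a(1-h_R)k_R\D\nu+\int a(G-G_R)\D\nu\longrightarrow0.
\end{align*}
The functions $d_R$ are bounded in $L^2(\nu)$ and $\phi\in P^2(\nu)$, so $\int\phi d_R\D\nu\to0$. Moreover, $\int\phi G_R\D\nu\to\int\phi G\D\nu$ by (iii) and dominated convergence. Step 1 follows.

{\sc Step 2.} $\int\phi k_R\D\nu\to0$.

Let $T$ be the operator on $P^2(\nu)$ that corresponds to $C|_{[u]}$ under \eqref{unitary}. Then $T1=\phi$ and $\|T\|\leqslant\|C\|$. Since $h_R\in P^4(\nu)\subseteq P^2(\nu)$, it follows from \eqref{local} that $Th_R$ lies in the $L^2(\nu)$-closure of $\afr h_R$. By (ii) and \eqref{exact}, the function $k_R\in L^2(\nu)$ annihilates $\afr h_R$. Hence $\int(Th_R)k_R\D\nu=0$, and
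\begin{align*}
\Big|\int\phi k_R\D\nu\Big|=\Big|\int\big(T(1-h_R)\big)k_R\D\nu\Big|\leqslant\|C\|\,\|h_R-1\|_2\,\|k_R\|_2.
\end{align*}
By \eqref{small}, this proves Step 2, and with it the theorem.
\end{proof}

\section{Towards Reflexivity of Subnormal Families}
We continue to work in a fixed model $(\mu,\afr,\hh)$. Set
\begin{align*}
\bfr=\{\psi\in L^\infty(\mu)\colon\psi\hh\subseteq\hh\}.
\end{align*}
This is a unital algebra containing $\afr$.

\subsection{A pointwise estimate}
The norm inequality $\|Cf\|\leqslant\|C\|\,\|f\|$ turns out to hold pointwise when $C\in\rr(\afr)$.

\begin{pro}\label{pointwise}
If $C\in\rr(\afr)$ and $f\in\hh$, then $|Cf|\leqslant\|C\|\,|f|$ almost everywhere.
\end{pro}
\begin{proof}
Put $\nu=\mu_f$. By \eqref{local} and \eqref{unitary}, $Cf=\phi f$ for some $\phi\in P^2(\nu)$. Let
\begin{align*}
\varOmega=\{\lambda\in\cbb\colon|\lambda|>\|C\|\},\qquad E=\{x\in X\colon\phi(x)\in\varOmega\}.
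\end{align*}
We have to show that $\nu(E)=0$.

{\sc Step 1.} If $g\in L^2(\nu)$ and $\int ag\D\nu=0$ for all $a\in\afr$, then
\begin{align}\label{cauchy}
\int\frac g{\phi-\lambda}\D\nu=0\quad\text{for almost every }\lambda\in\varOmega.
\end{align}

Take $\lambda\in\varOmega$ such that $\nu(\{\phi=\lambda\})=0$; this excludes only countably many points. The Neumann series shows that $(C-\lambda)^{-1}\in\rr(\afr)$. The vector $u=(C-\lambda)f=(\phi-\lambda)f$ belongs to $\hh$ and satisfies
\begin{align*}
\D\mu_u=|\phi-\lambda|^2\D\nu,\qquad(C-\lambda)^{-1}u=\frac1{\phi-\lambda}\,u.
\end{align*}
In particular, $(\phi-\lambda)^{-1}\in P^2(\mu_u)$. We shall apply Theorem \ref{limit} to the operator $(C-\lambda)^{-1}$, the vector $u$ and the density
\begin{align*}
G=\frac g{|\phi-\lambda|^2}.
\end{align*}
Since $G\D\mu_u=g\D\nu$, condition (ii) of that theorem holds and its conclusion is \eqref{cauchy}. Condition (iii) says that $\int|g|\,|\phi-\lambda|^{-1}\D\nu<\infty$. This is true for almost every $\lambda$ by Tonelli's theorem, because the area integral of $|z-\lambda|^{-1}$ over a fixed disc is bounded in $z$. To verify (i), note that
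\begin{align*}
I_n(\lambda):=n^{2/3}\int_{\{|G|>n\}}|G|^{4/3}\D\mu_u
=n^{2/3}\int_{\{|\phi-\lambda|^2<|g|/n\}}\frac{|g|^{4/3}}{|\phi-\lambda|^{2/3}}\D\nu.
\end{align*}
As $\int_{|z|<r}|z|^{-2/3}\D A(z)=\frac{3\pi}2r^{4/3}$, Tonelli's theorem gives
\begin{align*}
\int_\varOmega I_n(\lambda)\D A(\lambda)\leqslant\frac{3\pi}2\,n^{2/3}\int|g|^{4/3}\Big(\frac{|g|}n\Big)^{2/3}\D\nu=\frac{3\pi}2\int|g|^2\D\nu.
\end{align*}
By Fatou's lemma, $\liminf_nI_n(\lambda)<\infty$ for almost every $\lambda\in\varOmega$. This proves Step 1.

{\sc Step 2.} The characteristic function $\chi_E$ belongs to $P^2(\nu)$.

Let $g$ be as in Step 1 and let $\eta$ be a smooth function with compact support in $\varOmega$. By the Cauchy--Pompeiu formula,
\begin{align*}
\eta(z)=\frac1\pi\int_\varOmega\frac{\bar\partial\eta(\lambda)}{z-\lambda}\D A(\lambda),\quad z\in\cbb.
\end{align*}
Thus Fubini's theorem and \eqref{cauchy} imply that $\int(\eta\circ\phi)\,g\D\nu=0$. Letting $\eta$ tend boundedly to $\chi_\varOmega$, we get $\int\chi_Eg\D\nu=0$. Step 2 now follows from the Hahn--Banach theorem.

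{\sc Step 3.} $\nu(E)=0$.

By Step 2, the vectors $f_1=\chi_Ef$ and $f_2=f-f_1$ belong to $\hh$. Every member of $[f_2]$ vanishes almost everywhere on $E$, and hence so does $Cf_2$. Therefore $Cf_1=\phi f$ almost everywhere on $E$, and
\begin{align*}
\int_E|\phi|^2\D\nu\leqslant\|Cf_1\|^2\leqslant\|C\|^2\|f_1\|^2=\|C\|^2\nu(E).
\end{align*}
Since $|\phi|>\|C\|$ on $E$, this forces $\nu(E)=0$.
\end{proof}

\begin{rem}
Equality \eqref{cauchy} would be immediate if $G$ belonged to $L^2(\mu_u)$, that is, if $\int|g|^2|\phi-\lambda|^{-2}\D\nu$ were finite. Averaging over $\lambda$ does not give this, because $|z|^{-2}$ is not locally integrable in the plane. The truncation procedure serves to overcome this logarithmic divergence.
\end{rem}

\subsection{Consistent systems of symbols}
Let $C\in\rr(\afr)$. By Proposition \ref{pointwise}, to each $f\in\hh$ there corresponds a measurable function $\phi_f$ such that
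\begin{align}\label{symbols}
Cf=\phi_ff\quad\text{and}\quad|\phi_f|\leqslant\|C\|.
\end{align}
The uniform bound makes these symbols consistent with one another.

\begin{pro}\label{mult}
Every $C\in\rr(\afr)$ is the operator of multiplication by a member of $\bfr$.
\end{pro}
\begin{proof}
We first show that for any $f,g\in\hh$,
\begin{align}\label{consistent}
\phi_f=\phi_g\quad\text{almost everywhere on }\{f\neq0\}\cap\{g\neq0\}.
\end{align}
By \eqref{symbols} and the linearity of $C$, outside a single null set we have
\begin{align}\label{linear}
(\phi_f-\phi_g)f=(\phi_{f+tg}-\phi_g)(f+tg),\quad t\in\mathbb Q+\mathrm i\mathbb Q.
\end{align}
Suppose that at a point $x$ outside this set we have $f(x)\neq0$, $g(x)\neq0$ and $\phi_f(x)\neq\phi_g(x)$. Taking $t=1$ in \eqref{linear}, we see that $g(x)=cf(x)$ for some $c\in\cbb\setminus\{0\}$. Then \eqref{linear} and \eqref{symbols} give
\begin{align*}
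|\phi_f(x)-\phi_g(x)|\leqslant2\|C\|\,|1+tc|,\quad t\in\mathbb Q+\mathrm i\mathbb Q.
\end{align*}
Letting $t\to-1/c$, we reach a contradiction. So \eqref{consistent} holds.

Since $\mu$ is finite, there is a sequence $\{f_j\}$ in $\hh$ for which the set $Z=\bigcup_j\{f_j\neq0\}$ has the largest possible measure. Every $f\in\hh$ then vanishes almost everywhere off $Z$. By \eqref{consistent}, there is $\phi\in L^\infty(\mu)$ which agrees with $\phi_{f_j}$ almost everywhere on $\{f_j\neq0\}$ for each $j$. Using \eqref{consistent} once more, we get $Cf=\phi f$ for all $f\in\hh$. In particular, $\phi\in\bfr$.
\end{proof}

\subsection{Factorization of functionals}
To factor a functional of the form \eqref{nuclear}, we first replace the sequence $\{f_j\}$ by one vector which is seldom much smaller than its terms.

\begin{lem}\label{gauss}
Let $f_1,f_2,\ldots\in\hh$ satisfy $\sum_j\|f_j\|^2<\infty$, and put $F=(\sum_j|f_j|^2)^{1/2}$. Let $\varGamma$ be a measurable function such that $|\varGamma|\leqslant FK$ for some nonnegative $K\in L^2(\mu)$. Then there is $u\in\hh$ such that $u\neq0$ almost everywhere on $\{\varGamma\neq0\}$ and
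\begin{align}\label{negative}
\int_{\{\varGamma\neq0\}}|\varGamma|^{4/3}|u|^{-2/3}\D\mu<\infty.
\end{align}
\end{lem}
\begin{proof}
Let $\gamma_1,\gamma_2,\ldots$ be independent standard complex Gaussian variables on a probability space with measure $\mathbb P$. The series $u=\sum_j\gamma_jf_j$ converges in $L^2(\mathbb P\times\mu;\ell^2)$, and $u\in\hh$ almost surely. For almost every $x$ with $F(x)>0$, the vector $u(x)$ is a complex Gaussian vector in $\ell^2$ whose covariance operator has trace $F(x)^2$. Diagonalizing this operator, we see that $|u|(x)^2$ has the distribution of $F(x)^2\sum_ip_i|\gamma_i|^2$, where $p_i\geqslant0$ and $\sum_ip_i=1$. The function $s\mapsto s^{-1/3}$ is convex, so
\begin{align*}
\mathbb E\,|u|(x)^{-2/3}\leqslant c_0F(x)^{-2/3},\qquad c_0:=\mathbb E\,|\gamma_1|^{-2/3}<\infty.
\end{align*}
By Tonelli's theorem and H\"older's inequality, the expected value of the integral in \eqref{negative} is at most
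\begin{align*}
c_0\int F^{2/3}K^{4/3}\D\mu\leqslant c_0\|F\|_2^{2/3}\|K\|_2^{4/3}<\infty.
\end{align*}
Hence almost every realization of $u$ has the required properties.
\end{proof}

Thomson's extremal problem can now be posed in a space $L^p(\mu_u)$.

\begin{pro}\label{factor}
If $f_j,k_j\in\hh$ for $j\geqslant1$ and $\sum_j\|f_j\|\,\|k_j\|<1$, then there are $f,k\in\hh$ such that $\|f\|\,\|k\|<1$ and
\begin{align*}
\sum_{j=1}^\infty\is{\psi f_j}{k_j}=\is{\psi f}k,\quad\psi\in\bfr.
\end{align*}
\end{pro}
\begin{proof}
Denote the left-hand side by $L(\psi)$. We may assume that $L\neq0$ and, after rescaling, that $\|f_j\|=\|k_j\|$ for all $j$. Put $\varGamma(x)=\sum_j\is{f_j(x)}{k_j(x)}_{\ell^2}$. Then $L(\psi)=\int\psi\varGamma\D\mu$ and $\int|\varGamma|\D\mu<1$. Lemma \ref{gauss} applies with $K=(\sum_j|k_j|^2)^{1/2}$. Normalize the resulting vector $u$ so that $\nu:=\mu_u$ is a probability measure, and let $G=\varGamma/|u|^2$ on $\{u\neq0\}$. Then
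\begin{align*}
L(\psi)=\int\psi G\D\nu\quad(\psi\in\bfr),\qquad\int|G|\D\nu<1,\qquad\int|G|^{4/3}\D\nu<\infty,
\end{align*}
where the last integral is finite by \eqref{negative}. By dominated convergence, there is an integer $m\geqslant2$ such that the norm of $G$ in $L^{2m/(2m-1)}(\nu)$ is less than $1$.

Let $Y$ be the closure of $\bfr$ in $L^{2m}(\nu)$. The functional $L$ extends to $Y$ and has norm $c\in(0,1)$ there. As $Y$ is a reflexive Banach space, there is $h\in Y$ with $\|h\|_{2m}=1$ and $L(h)=c$. For $\psi\in\bfr$, the function
\begin{align*}
\mathbb R\ni s\longmapsto c\,\|h+s\psi\|_{2m}-\re L(h+s\psi)
\end{align*}
is nonnegative and vanishes at $0$, so its derivative at $0$ is zero. Applying this to $\psi$ and to $\mathrm i\psi$, we obtain
\begin{align}\label{euler}
L(\psi)=c\int\psi\,h^{m-1}\bar h^m\D\nu,\quad\psi\in\bfr.
\end{align}
If $\psi_n\in\bfr$ and $\psi_n\to h$ in $L^{2m}(\nu)$, then $\psi_n^j\to h^j$ in $L^2(\nu)$ for $1\leqslant j\leqslant m$. Hence the vectors $f=h^{m-1}u$ and $k=c\,h^mu$ belong to $\hh$. Since $\nu$ is a probability measure, $\|f\|\leqslant1$ and $\|k\|=c<1$. Finally, \eqref{euler} says that $L(\psi)=\is{\psi f}k$.
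\end{proof}

\section{Reflexivity of Subnormal Families}
\subsection{Arbitrary families}
Propositions \ref{mult} and \ref{factor} combine to give the main result of the paper.

\begin{thm}\label{main}
Let $\sss\subseteq\ogr\hh$ be a jointly subnormal family. Then
\begin{enumerate}
\item[(i)] $\rr(\sss)$ has property $(\mathbb A_1(1))$,
\item[(ii)] $\rr(\sss)$ is the closure of $\alg(\sss)$ both in the weak$^*$ topology and in the weak operator topology.
\end{enumerate}
In particular, $\sss$ is reflexive.
\end{thm}
\begin{proof}
(i) Let $L$ be a weak$^*$ continuous functional on $\rr(\sss)$ with $\|L\|<1$. Write it in the form \eqref{nuclear}, and apply Lemma \ref{model} to the vectors $f_j$. We identify the resulting subspace $\hh_0$ with the space of a model $(\mu,\afr,\hh_0)$. Every $C\in\rr(\sss)$ leaves $\hh_0$ invariant, so we may replace each $k_j$ by its orthogonal projection onto $\hh_0$. By \eqref{local}, $C|_{\hh_0}\in\rr(\afr)$. Hence, by Proposition \ref{mult}, $C|_{\hh_0}$ is multiplication by a member of $\bfr$. Proposition \ref{factor} now provides $f,k\in\hh_0$, independent of $C$, such that $\|f\|\,\|k\|<1$ and $L(C)=\is{Cf}k$ for all $C\in\rr(\sss)$.

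(ii) The weak$^*$ closure of $\alg(\sss)$ is contained in its weak operator closure, which is contained in $\rr(\sss)$. Suppose that some $C\in\rr(\sss)$ is not in the weak$^*$ closure of $\alg(\sss)$. By the Hahn--Banach theorem, there is a weak$^*$ continuous functional $L$ on $\rr(\sss)$ which vanishes on $\alg(\sss)$ but not at $C$. By (i), $L=\is{\,\cdot\,f}k$ for some $f,k\in\hh$. Then $k$ is orthogonal to $\alg(\sss)f$ but not to $Cf$, contrary to \eqref{local}.
\end{proof}

\subsection{Linear subspaces}
Reflexivity is inherited by weak$^*$ closed subspaces, and distances to them within the algebra can be computed on single vectors.

\begin{cor}\label{subspaces}
Let $\sss\subseteq\ogr\hh$ be jointly subnormal and let $\mm$ be a weak$^*$ closed linear subspace of $\rr(\sss)$. Then
\begin{enumerate}
\item[(i)] $\dist(T,\mm)=\sup_{\|f\|\leqslant1}\dist(Tf,\mm f)$ for every $T\in\rr(\sss)$,
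\item[(ii)] if $T\in\ogr\hh$ and $Tf\in\overline{\mm f}$ for all $f\in\hh$, then $T\in\mm$,
\item[(iii)] the weak$^*$ and weak operator topologies coincide on $\rr(\sss)$.
\end{enumerate}
\end{cor}
\begin{proof}
(i) The inequality ``$\geqslant$'' is obvious. By duality, $\dist(T,\mm)$ is the supremum of $|L(T)|$ over the weak$^*$ continuous functionals $L$ on $\rr(\sss)$ with $\|L\|<1$ and $L|_\mm=0$. By Theorem \ref{main}\,(i), each of them equals $\is{\,\cdot\,f}k$ with $\|f\|,\|k\|\leqslant1$. Then $k\perp\mm f$, so $|L(T)|\leqslant\dist(Tf,\mm f)$.

(ii) Since $\mm f\subseteq\overline{\alg(\sss)f}$ for every $f$, we infer from \eqref{local} that $T\in\rr(\sss)$. Now use (i).

(iii) By Theorem \ref{main}\,(i), both topologies are induced by the functionals $\is{\,\cdot\,f}k$, where $f,k\in\hh$.
\end{proof}

\subsection{Particular classes}
We close with three situations covered by Theorem \ref{main}. The first one answers the question recalled in the Introduction.

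\begin{cor}
Each of the following families is reflexive and generates a weak$^*$ closed unital algebra with property $(\mathbb A_1(1))${\em :}
\begin{enumerate}
\item[(i)] a subnormal tuple $(S_1,\ldots,S_d)$,
\item[(ii)] any set of operators $r(S)$, where $S$ is a fixed subnormal operator and the $r$ are rational functions with poles off $\sigma(S)$,
\item[(iii)] a strongly continuous one-parameter semigroup of subnormal operators.
\end{enumerate}
\end{cor}
\begin{proof}
It suffices to know that these families are jointly subnormal. For (i) this is the definition. In case (ii), the spectrum of the minimal normal extension $N$ of $S$ is contained in $\sigma(S)$ (cf.\ \cite{con}), so the commuting normal operators $r(N)$ extend the operators $r(S)$. In case (iii), It\^o's theorem \cite{ito} states that the semigroup extends to a semigroup of normal operators.
\end{proof}

\begin{rem}
The formula in Corollary \ref{subspaces}\,(i) is asserted only for $T\in\rr(\sss)$. We do not prove that its two sides are comparable for all $T\in\ogr\hh$, that is, that jointly subnormal families are hyperreflexive. Step 3 of the proof of Proposition \ref{pointwise} needs $\chi_Ef$ to lie in $\hh$ exactly, and we have no approximate substitute for it.
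\end{rem}

\end{document}
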